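\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\fL}{\mathfrak{L}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
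\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Positivity of Refined Gopakumar--Vafa Invariants]
{Positivity of Refined Gopakumar--Vafa Invariants of Toric Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification} Primary 14N35; Secondary 14D21, 53C26.}

\begin{abstract}
The refined Gopakumar--Vafa invariants $N^\beta_{j_L,j_R}$ are read off from a two-variable
deformation of the Gromov--Witten partition function. We prove that for every semi-projective
toric Calabi--Yau threefold they are the multiplicities of a finite dimensional representation
of $SU(2)\times SU(2)$. The only classes excluded are those supported on one side of the toric
polygon, for which the right spin need not be defined. The left spin is obtained from the
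factorization of instanton moduli spaces, and the right spin from Hodge theory on their
twistor spaces.
\end{abstract}

\maketitle

\section{Introduction}

A toric Calabi--Yau (TCY) threefold is semi-projective if it is a projective crepant resolution
of an affine toric variety with a torus fixed point. Such threefolds are given by the regular
unimodular triangulations of convex lattice polygons. They include the resolved conifold, the
canonical bundles of toric del Pezzo surfaces, and the projective toric crepant resolutions of
abelian quotients of $\C^3$.

The Gromov--Witten partition function of a TCY threefold is computed by the topological vertex
\cite{akmv,lllz}, and the Gopakumar--Vafa (GV) invariants $n^g_\beta$ are obtained by resumming
its logarithm. Konishi \cite{ko} proved that they are integers and vanish for large $g$,
extending a result of Peng \cite{peng}. The same statements have since been proved for compact
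threefolds \cite{ip,diw} and for toric threefolds with an outer brane \cite{yu}.

Gopakumar and Vafa \cite{gv} predicted more. The BPS states of class $\beta$ should form a finite
dimensional representation of $SU(2)_L\times SU(2)_R$, of which the $n^g_\beta$ are only signed
traces. Candidates $N^\beta_{j_L,j_R}$ for its multiplicities, the refined GV invariants, are
given by the refined topological vertex \cite{ikv} and, in general, by the index of Nekrasov and
Okounkov \cite{no}; see also \cite{ckk}. Their definition shows neither that they are nonnegative
nor that only finitely many are nonzero. The closest earlier result that we know is due to Zhao
\cite{zhao}. He proves a GV/stable pairs correspondence for local surfaces, which gives the
refined product formula, and hence positivity, for local $\PP^2$ and local $\PP^1\times\PP^1$.

In this article we prove positivity and finiteness for all semi-projective TCY threefolds.
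By embeddings and flops we reduce the problem to the instanton partition function of a linear
quiver, which is the character of a local cohomology group. The proof then has one part for
each spin. For the left spin we construct a composition series of the local cohomology and
compute its factors by factorization. This lifts to modules the kind of argument used for
integrality in \cite[\S5.3]{ok}; compare also \cite{me}. For the right spin we prove a hard
Lefschetz theorem for the complex moment map. It uses the deformation of Witten \cite{wi} and
the Hodge theory of hyperholomorphic bundles \cite{ve,hi}. We do not identify the resulting
representation with the sheaf-theoretic one proposed in \cite{mt}.

Section \ref{PF} defines the two partition functions and section \ref{MR} states the results.
In section \ref{TCY} we deduce the main theorem from two propositions on instantons, which are
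proved in sections \ref{PL} and \ref{PR}. The proofs of two lemmas are in the appendices.

\section{Partition Function}\label{PF}

\subsection{Notations}
Let $q,u$ be variables. We put $q_1=qu$, $q_2=q^{-1}u$ and
\[
c=\frac{q}{(1-qu)(1-qu^{-1})},\qquad
\chi_j(q)=q^{2j}+q^{2j-2}+\dots+q^{-2j}.
\]
Thus $c^{-1}=q+q^{-1}-u-u^{-1}$. Rational functions are expanded in increasing powers of $q$.
For an integral combination of monomials $F=\sum a_ww$ we write $F^\vee=\sum a_ww^{-1}$ and
\[
\det F=\prod w^{a_w},\qquad \Exp F=\prod(1-w)^{-a_w},\qquad
[F]=\prod(w^{-\frac12}-w^{\frac12})^{a_w}.
\]
The inverse of $\Exp$ is denoted by $\Log$. For partitions $\nu,\mu$ we set
\[
\sV_\nu=u\sum_{(i,j)\in\nu}q_1^{i-1}q_2^{j-1},\qquad
f_\nu=(-1)^{|\nu|}\det \sV_\nu,\qquad
\sE_{\nu\mu}=\sV_\nu+\sV_\mu^\vee+c^{-1}\sV_\nu\sV_\mu^\vee .
\]
Then $\sE_{\nu\mu}=\sE_{\mu\nu}^\vee$ is a sum of $|\nu|+|\mu|$ monomials, and
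$\det\sE_{\nu\mu}=\det\sV_\nu/\det\sV_\mu$.

\subsection{Refined Partition Function}\label{refined}
Let $P$ be a convex lattice polygon with a unimodular triangulation which is regular, that is,
induced by a convex height function. Let $X$ be the corresponding TCY threefold. Each lattice
point $v\in P$ gives a divisor $D_v$. Each interior edge $e$ gives a curve $C_e$ with normal
bundle $\cO(n_e-1)\oplus\cO(-n_e-1)$. A class $\beta\in H_2(X,\Z)$ is determined by the function
$v\mapsto\beta\cdot D_v$, so we write $Q^\beta=\prod_vT_v^{\beta\cdot D_v}$ with variables $T_v$,
and $Q_e=Q^{[C_e]}$. We call $\beta$ a {\em boundary class} if this function is supported on one
side of $P$. There is no nonzero boundary class if all sides of $P$ have lattice length one.
We define $\delta(\beta)\in\Z/2$ as the parity of $\sum_{v\in2\Z^2}\beta\cdot D_v$. It satisfies
$\delta([C_e])=n_e+1$.

Let $Y\subset X$ be a compact torus fixed subscheme of dimension at most one. Its virtual tangent
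space has the form $\sum_i(w_i-u^2w_i^{-1})$, where $u^2$ is the weight of the anticanonical
bundle. A {\em slope} $\sigma$ is a generic real direction in the subtorus $u^2=1$, and
$\ind_\sigma Y=\sum_i\operatorname{sign}\sigma(w_i)$.

\begin{definition}[{\cite[\S8]{no}}]
The {\em refined partition function} $\cZ^\sigma_X$ is the quotient of
$\sum_Y(-q)^{\chi(\cO_Y)}(-u)^{\ind_\sigma Y}Q^{[Y]}$ by its term with $[Y]=0$.
\end{definition}

We use the following known facts.
\begin{enumerate}
\item[(Z1)] $\cZ_X^\sigma$ is a sum, over assignments of partitions to the interior edges, of
products of weights attached to the triangles and the edges. At $u=1$ it is the partition function
of the topological vertex. Moreover $\chi(\cO_Y)+\ind_\sigma Y\equiv\delta([Y])$ modulo $2$.
See \cite[\S4]{mnop}.
\item[(Z2)] If all sides of $P$ have length one, then $\cZ_X^\sigma$ is independent of $\sigma$.
Indeed, it is a limit of the reduced $K$-theoretic Donaldson--Thomas series, which equals the
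stable pairs series \cite{klt}. The spaces of stable pairs are proper in this case, so the latter
series depends on the torus only through $u$ \cite[\S7]{no}.
\end{enumerate}

\subsection{Instanton Partition Function}\label{inst}
See \cite{na,ny} for the basic facts used here. Fix positive multiples of four
$r_1,\dots,r_{m-1}$, put $r_0=r_m=0$, and assume that
\begin{equation}\label{af}
2r_a>r_{a-1}+r_{a+1}\qquad(0<a<m).
\end{equation}
For $\vec n=(n_a)$ let $V_a=\C^{n_a}$ and $W_a=\C^{r_a}$. We consider quadruples
$p=(B_1,B_2,I,J)$ of maps $B_i:V_a\to V_a$, $I:W_a\to V_a$, $J:V_a\to W_a$, given for all $a$.
A quadruple is {\em stable} if the image of $I$ generates $\bigoplus V_a$ under $B_1,B_2$. Let
\[
M=\{p\text{ stable}\mid [B_1,B_2]+IJ=0\}\big/\textstyle\prod_a GL(V_a).
\]
This is a product of moduli spaces of framed sheaves on $\PP^2$. It is a smooth symplectic variety
of dimension $2d$, where $d=\sum r_an_a$. The deformation complex of the direct sum of the
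quadruples has the off-diagonal block
\begin{multline}\label{monad}
\Hom(V_a,V_{a+1})\xrightarrow{d_0}
\Hom(V_a,V_{a+1})^{2}\oplus\Hom(W_a,V_{a+1})\oplus\Hom(V_a,W_{a+1})\\
\xrightarrow{d_1}\Hom(V_a,V_{a+1}).
\end{multline}
Its only cohomology is a vector bundle $E_a$ in the middle. We put
\[
E=\textstyle\bigoplus_aE_a,\qquad \cE=\Lambda^\bullet E\otimes(\det E)^{-1/2}.
\]
Up to a constant character, the square root is a product of even powers of the bundles $\det V_a$.

Let $s$ run over the standard basis vectors of all the $W_a$, and let $A$ be the torus with
coordinates $t_s$; half-integral characters of $A$ are allowed. We give $B_1$, $B_2$, the $s$-th
column of $I$ and the $s$-th row of $J$ the characters $q_1$, $q_2$, $ut_s$ and $ut_s^{-1}$.
The exponent of $u$ is called the {\em degree}, and the middle term of \eqref{monad} has degree
zero. The variable $q$ belongs to the group $SL_2$ acting on $(B_1,B_2)$.

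Choose a real diagonal matrix $\theta=(\theta_s)$ with distinct entries and a small $\epsilon>0$.
The flow of
\[
\Theta(B_1,B_2,I,J)=(\epsilon B_1,-\epsilon B_2,I\theta,-\theta J)
\]
has isolated fixed points on $M$, indexed by tuples of partitions $(\nu_s)$. Let $L$ be the closed
subset of points which converge under the backward flow. It does not depend on $\epsilon$: it
consists of the points which have a limit under the flow with $\epsilon=0$, and whose limit has
nilpotent $B_2$. Since $L$ is a union of affine cells of dimension $d$, local cohomology along
$L$ is concentrated in $H^d_L(M,\cE)$. We shift the degree on this group by $+d$.

A {\em charge} $\gamma$ is a pair of $\vec n$ and a character $t^w$ of $A$. We write
$|\gamma|=\sum n_a$ and $e^\gamma=t^w\prod z_a^{n_a}$, and we denote by
$H_\gamma\subset H^d_L(M,\cE)$ the weight space of $t^w$. The scalars in $GL(W_a)$ act trivially
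on $M$, so the exterior degree in $E$ is an additive function of $\gamma$. Let $\delta(\gamma)$ be
its parity.

\begin{definition}
The {\em instanton partition function} is
$\cZ^{\rm inst}=\sum_\gamma(-1)^{\delta(\gamma)}\ch H_\gamma\,e^\gamma$.
\end{definition}

Write $s\in a$ if $s$ is a basis vector of $W_a$, and $\sE_{ss'}=\sE_{\nu_s\nu_{s'}}$. The
filtration by cells gives Nekrasov's sum
\begin{equation}\label{nek}
\cZ^{\rm inst}=\sum_{(\nu_s)}\prod_a z_a^{n_a}\,
\frac{\prod_{s\in a+1,\,s'\in a}[t_st_{s'}^{-1}\sE_{ss'}]}
{\prod_{s,s'\in a}[ut_st_{s'}^{-1}\sE_{ss'}]},\qquad n_a=\sum_{s\in a}|\nu_s|,
\end{equation}
expanded first in the ratios $t_s/t_{s'}$ with $\theta_s>\theta_{s'}$ and then in $q$. In
particular the $q$-weights of $H_\gamma$ are bounded below and have finite multiplicities.

\section{Main Results}\label{MR}

\begin{definition}
We define $\Omega_\beta(q,u)$ by $\Log\cZ^\sigma_X=c\sum_{\beta\ne0}\Omega_\beta(q,u)Q^\beta$.
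\end{definition}

A priori $\Omega_\beta$ is a Laurent series in $q$ which depends on $\sigma$.

\begin{theorem}\label{main}
Let $X$ be a semi-projective TCY threefold and let $\beta$ be a class which is not a boundary
class. Then $\Omega_\beta$ is independent of $\sigma$, and
\[
\Omega_\beta(q,u)=-\sum_{j_L,j_R\in\frac12\Z_{\ge0}}(-1)^{2j_L+2j_R}
N^\beta_{j_L,j_R}\,\chi_{j_L}(q)\chi_{j_R}(u)
\]
with nonnegative integers $N^\beta_{j_L,j_R}$. Only finitely many of them are nonzero, and these
satisfy $2j_L+2j_R\equiv\delta(\beta)+1$ modulo $2$.
\end{theorem}

Some restriction on $X$ and on $\beta$ is necessary. For the zero section of
$\cO(n-1)\oplus\cO(-n-1)\to\PP^1$ one finds $\Omega=-(-u)^{\pm n}$, where the sign in the exponent
depends on $\sigma$. This has the required form only for $n=0$. For $n=1$ the class is a boundary
class, and for $n\ge2$ the fan is not convex.

The theorem follows from two propositions on the function $\cZ^{\rm inst}$.

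\begin{prop}\label{left}
There are finite dimensional graded $SL_2$-modules $U_\gamma$ such that
\[
\Log\cZ^{\rm inst}=c\sum_{|\gamma|>0}(-1)^{\delta(\gamma)}\ch U_\gamma\,e^\gamma .
\]
\end{prop}

\begin{prop}\label{right}
The grading of $U_\gamma$ is the weight grading of a second action of $SL_2$ which commutes with
the first.
\end{prop}

Let us compare the theorem with \cite[Corollary 3.4]{ko}. The GV invariants are defined by
$\Omega_\beta(q,1)=-\sum_gn^g_\beta(2-q-q^{-1})^g$. Since
$\chi_j(q)=\sum_g\binom{2j+g+1}{2g+1}(q-2+q^{-1})^g$, we obtain
\[
(-1)^{g+\delta(\beta)+1}n^g_\beta=\sum_{j_L,j_R}(2j_R+1)\binom{2j_L+g+1}{2g+1}N^\beta_{j_L,j_R}.
\]
So, for the threefolds and classes of the theorem, integrality and vanishing take the following
stronger form.

\begin{cor}
If $\Omega_\beta\neq0$, let $g_\beta$ be the largest value of $2j_L$ which occurs. Then
$n^g_\beta=0$ for $g>g_\beta$, and the integers $n^g_\beta$ with $0\le g\le g_\beta$ satisfy
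\[
(-1)^{g+\delta(\beta)+1}n^g_\beta\ \ge\ \binom{g_\beta+g+1}{2g+1}\,|n_\beta^{g_\beta}|\ >\ 0 .
\]
\end{cor}

\section{Toric Calabi--Yau Threefold and Instanton Partition Function}\label{TCY}

In this section we deduce theorem \ref{main} from the two propositions. The flop formula and the
comparison with Nekrasov's sum are known in the vertex formalism \cite{km,ak,ta2,ikv,ta1}. We
derive the precise forms that we need, since signs and powers of $u$ matter here.

\subsection{Refined Vertex}
Choose lattice coordinates $(a,b)$. An edge $s=[(a,b),(a,b+1)]$ is called {\em vertical}. A
triangle with a vertical side is called {\em preferred}; its type is $+$ or $-$ as it lies to the
right or to the left of that side. If the triangles on the two sides of $s$ have apexes
$(a\pm1,b_\pm)$, the framing of $s$ is $n_s=b_++b_--2b-1$.

On the ring of symmetric functions let $D$ be the degree operator, let $\Gamma_-(F)$ be
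multiplication by $\exp\sum_kp_k(F)p_k/k$, and let $\Gamma_+(F)$ be its adjoint. Then
\begin{equation}\label{comm}
\Gamma_+(F)\Gamma_-(G)=\Exp(FG)\,\Gamma_-(G)\Gamma_+(F),\qquad
Q^D\Gamma_\pm(F)=\Gamma_\pm(Q^{\mp1}F)Q^D .
\end{equation}
Put $\mathsf x_\nu=\sum_{i\ge1}q_1^{i-\frac12}q_2^{\nu_i}$ and
$\mathsf y_\nu=\sum_{j\ge1}q_2^{\frac12-j}q_1^{-\nu^t_j}$, so that
$\mathsf x_\nu\mathsf y_\mu=c+\sE_{\nu\mu}$, and
\[
\Psi^\pm_\nu=\Gamma_-(\pm u^{\pm\frac12}\mathsf x_\nu)\,\Gamma_+(\pm u^{\pm\frac12}\mathsf y_\nu).
\]

Let $\sigma$ tend to a direction which fixes the curves of the vertical edges pointwise. By
\cite[\S8]{no} and \cite[\S4]{ar}, the weight of a preferred triangle becomes the refined vertex of
\cite{ikv}, up to factors which depend on one leg only. We move these factors, and the hook
product in the refined vertex, to the edges. The gluing rules then read as follows.
\begin{enumerate}
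\item[(V1)] A preferred triangle of type $\pm$ with $\nu$ on its vertical side contributes the
operator $\Psi^\pm_\nu$. It acts from the lower side to the upper side, and its matrix elements are
taken in the Schur basis.
\item[(V2)] A nonvertical edge $e$ between two preferred triangles contributes $Q_e^D$.
\item[(V3)] A vertical edge $s$ carrying $\nu$ contributes
$Q_s^{|\nu|}f_\nu^{n_s}/[u\sE_{\nu\nu}]$.
\end{enumerate}
For general $n_s$, rule (V3) follows from the edge term of \cite[\S4]{mnop}. Raising $n_s$ by one
adds $\sum_{(i,j)\in\nu}(i-j)$ to $\chi(\cO_Y)$, and it adds the sum of the hook lengths,
$\sum(i+j-1)$, to the index. So it multiplies the weight by $f_\nu$.

\subsection{Flop}

\begin{lemma}\label{flop}
Assume that all sides of $P$ have length one. Let $X^+$ be a semi-projective threefold obtained
from $X$ by flipping an edge $e$, and put $Q=Q_e$. Then
$\Log\cZ_X+cQ=\Log\cZ_{X^+}+cQ^{-1}$.
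\end{lemma}

\begin{proof}
Choose coordinates in which $e$ is a diagonal of the unit square and the lower triangle has type
$+$. By (Z2) we may use the rules above. Let $\nu,\mu$ be the partitions on the left and right
sides of the square. By \eqref{comm},
\[
\frac{\Psi^-_\mu Q^D\Psi^+_\nu}{\Exp(-Q(c+\sE_{\nu\mu}))}
=\frac{Q^D\,\Psi^+_\nu Q^{-D}\Psi^-_\mu\,Q^D}{\Exp(-Q^{-1}(c+\sE_{\mu\nu}))},
\]
and the matrix elements of both sides are polynomials in $Q$. We also have
\[
\Exp(-Q\sE_{\nu\mu})=Q^{|\nu|+|\mu|}f_\nu f_\mu^{-1}\Exp(-Q^{-1}\sE_{\mu\nu}).
\]
The flip inverts $Q$, multiplies the variables of the four sides by $Q$, and changes the framings
of the left and right sides by $+1$ and $-1$. These changes are exactly the factors above.

The weights of the top and bottom sides undergo no other change. Indeed, the edge term of
\cite{mnop} is a sum of two terms, one from each end. So the change is independent of the triangle
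beyond the side, and by (V2) it is trivial when that triangle is preferred. Therefore
$\cZ_X\Exp(cQ)=\cZ_{X^+}\Exp(cQ^{-1})$.
\end{proof}

\subsection{A Sequence of Polygons}
Put $r_a=4a(m-a)$, which satisfies \eqref{af}. Let $P_m$ be the polygon with vertices
$(a,\pm r_a/2)$, $0\le a\le m$. All its sides have length one. Let $X_m$ be given by a generic
small perturbation $h$ of the height function $a^2+b^2$. All triangles are then preferred. We
identify the $r_a$ vertical edges in column $a$ with the basis of $W_a$. For
$s=[(a,b),(a,b+1)]$ we put $\theta_s=h(a,b)-h(a,b+1)$ and
\begin{equation}\label{subst}
t_s=\frac{T_{a,b}}{T_{a,b+1}},\qquad z_a=\frac{(g_{a-1}g_{a+1})^{1/2}}{g_a},\qquad
\text{where }g_a=T_{a,r_a/2}\,T_{a,-r_a/2}.
\end{equation}
The monomials $t_s$ and $z_a$ are multiplicatively independent. For $s,s'$ in the same column or
in adjacent columns, we write $s\prec s'$ if the triangle on $s$ lies below that on $s'$ in a
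common vertical strip. This means $\theta_s>\theta_{s'}$. The product of the $Q_e$ between the two
triangles is $Q_{ss'}=t_s/t_{s'}$.

\begin{lemma}\label{engineer}
Let $\omega_{ss'}$ be $u+u^{-1}$ for edges in the same column and $-1$ for edges in adjacent
columns. Under \eqref{subst},
$\cZ_{X_m}=\Exp\big(c\sum_{s\prec s'}\omega_{ss'}Q_{ss'}\big)\,\cZ^{\rm inst}$.
\end{lemma}

\begin{proof}
Applying \eqref{comm} in every strip, we get
\[
\cZ_{X_m}=\sum_{(\nu_s)}\prod_s\frac{Q_s^{|\nu_s|}f_{\nu_s}^{n_s}}{[u\sE_{ss}]}
\prod_{s\prec s'}\Exp\big(\omega_{ss'}Q_{ss'}(c+\sE_{ss'})\big).
\]
In \eqref{nek}, a pair $s\prec s'$ contributes $\Exp(\omega_{ss'}Q_{ss'}\sE_{ss'})$ times a
monomial and a sign. The monomial is $\det(Q_{ss'}\sE_{ss'})$ for the same column and
$\det(Q_{ss'}\sE_{ss'})^{-1/2}$ for adjacent columns. The sign is $(-1)^{|\nu_s|+|\nu_{s'}|}$,
unless $s$ lies to the right of $s'$, in which case it is $+1$.

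We collect the factors which belong to one edge $s$. The number of edges above $s$ minus the number
below is $-2b-1$ in column $a$, and $-2b_\pm$ in column $a\pm1$. So the exponent of
$\det\sV_{\nu_s}$ is $n_s$. The sign for each box of $\nu_s$ is $(-1)^{1+b_++b_-}=(-1)^{n_s}$,
because all $r_a$ are divisible by four. The remaining factor for each box is
\[
z_a\cdot\frac{t_s^{-2b-1}g_a}{T_{a,b}T_{a,b+1}}\cdot
\prod_\pm\Big(\frac{t_s^{-2b_\pm}g_{a\pm1}}{T_{a\pm1,b_\pm}^2}\Big)^{-1/2}
=T_{a-1,b_-}T_{a+1,b_+}T_{a,b}^{n_s-1}T_{a,b+1}^{-n_s-1}=Q_s .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By (Z1), every monomial $q^iu^jQ^\beta$ in $\cZ_X^\sigma$ satisfies $i+j\equiv\delta(\beta)$. The
same then holds in $\Log\cZ_X^\sigma$, which gives the parity statement. It remains to show that
$(-1)^{\delta(\beta)}\Omega_\beta$ is the character of a finite dimensional
$SL_2\times SL_2$-module and is independent of $\sigma$.

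Consider $X_m$. The coefficient of $Q^\beta$ in the sum of lemma \ref{engineer}, with the terms $c$
removed, is $(-1)^{\delta(\beta)}$ times a series with nonnegative coefficients. Hence
$\delta(\gamma)=\delta(\beta)$ whenever $e^\gamma=Q^\beta$ and $H_\gamma\ne0$. So the assertion for
$X_m$ follows from the lemma and propositions \ref{left} and \ref{right}.

The height functions on $P_m$ for which every lattice point is a vertex form an open convex cone.
A generic segment in this cone joins any two regular unimodular triangulations by flips. By lemma
\ref{flop}, the assertion holds for all of them.

Now let $P$ be arbitrary. After a translation, $P\subset P_m$ for some $m$. Let $h_0$ be the lower
convex hull of the function which is $0$ at the lattice points of $P$ and $1$ at the other lattice
points of $P_m$. Call its maximal domains of linearity cells; $P$ is one of them. Let $h_1$ be a
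generic strictly convex function inducing the triangulation of $P$. For $R\gg0$, the function
$Rh_0+h_1$ induces a unimodular triangulation of $P_m$ which refines the cells. It defines a
threefold $X'\supset X$.

By (Z1), only connected torus invariant cycles contribute to $\Log\cZ^\sigma_{X'}$. Consider such a
cycle of class $\beta\in H_2(X,\Z)$. The nef divisor given by $h_0$ has degree zero on $\beta$, so
the cycle uses only edges interior to cells. Being connected, it lies in one cell $P'$. If
$P'\ne P$, then $v\mapsto\beta\cdot D_v$ is supported on $P\cap P'$, and $\beta$ is a boundary
class. For all other classes we therefore have $\Omega_\beta(X)=\Omega_\beta(X')$. The right hand
side is independent of $\sigma$ by (Z2). \qed

\section{Proof of Proposition \ref{left}}\label{PL}

\subsection{Outline of Proof}
Let $n=|\gamma|$. We regard $H_\gamma$ as a module over certain functions and vector fields on $M$.
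We show that it has a finite filtration by standard modules, which are attached to the strata of
$\Sym^n\C^2$. The module $U_\gamma$ is the multiplicity of the smallest stratum. The other
multiplicities are determined by factorization.

\subsection{Symmetries and Factorization}
Let $\fL$ be the Lie algebra of derivations of the free algebra $\C\langle x,y\rangle$ which kill
$[x,y]$. An element $\xi\in\fL$ induces a divergence free vector field $\bar\xi$ on $\C^2$. Every
such polynomial field arises in this way, from the cyclic derivatives of a lift of its Hamiltonian.

Substituting $(B_1,B_2)$ for $(x,y)$ and keeping $I,J$ fixed, we get an action of $\fL$ by vector
fields on $M$ and on the bundles $V_a$. It also acts on the moduli space $\hat M$ of quadruples for
$\bigoplus V_a$ and $\bigoplus W_a$, and it commutes with $A$. The space $M$ is a component of the
fixed locus of a subtorus of $A$ in $\hat M$, and $E$ is a sum of weight spaces of $T\hat M|_M$.
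So $\fL$ acts on $\cE$ and on $H_\gamma$.

By a {\em module} we mean a vector space graded by $q$-weight and degree, with an action of $\fL$
and commuting operators $\tr w$ for $w\in\C\langle x,y\rangle$. We require that
$[\xi,\tr w]=\tr\xi(w)$, and that the $\tr x^i$ act as the power sums in $\C[\Sym^n\C]$. Morphisms
preserve both gradings. Multiplication by $\tr w(B_1,B_2)$ makes $H_\gamma$ a module. The function
\[
\ell_1=-\tr(I\theta J)
\]
has degree two and commutes with all these operators.

Let $\kappa=(\kappa_1,\dots,\kappa_k)$ be a partition of $n$, and let $\aut(\kappa)$ be the group
permuting its equal parts. Write a point of $\prod\Sym^{\kappa_i}\C$ as a tuple of monic polynomials
$(\psi_i)$, and let $\Delta$ be the product of their pairwise resultants. The open set
$\mathcal X=\{\Delta\ne0\}$ is \'etale over $\Sym^n\C$. We denote the pullback of a module $S$ to
$\mathcal X$ by $S_\kappa$. For a polynomial $f$ define $\xi_f,\eta_f\in\fL$ by
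\[
\xi_f:(x,y)\mapsto\big(f(x),-\tfrac{d}{d\tau}f(x+\tau y)|_{\tau=0}\big),\qquad
\eta_f:(x,y)\mapsto(0,f(x)).
\]
Choose $e_i\in\C[\mathcal X][x]$ congruent to $1$ modulo $\psi_i^3$ and to $0$ modulo $\psi_j^3$
for $j\neq i$. Extending $f\mapsto\xi_f$ linearly over $\C[\mathcal X]$, we get operators
$\partial_i=\xi_{e_i}$ on $S_\kappa$.

We recall the factorization of $M$ (cf.\ \cite{bfg}). Over $\mathcal X$, decompose $\bigoplus V_a$
by the spectral projectors $e_i(B_1)$. The diagonal blocks of a quadruple satisfy the moment map
equation. The off-diagonal blocks of $B_2$ are uniquely determined by $[B_1,B_2]_{ij}=-I_iJ_j$,
and their images lie in $\C[B_1]\operatorname{im}I_i$. So the quadruple is stable if and only if
all its blocks are. This identifies the pullback of $M$ with a disjoint union of open subsets of
products of smaller moduli spaces. The same holds for $\hat M$, so $E$ becomes the direct sum of
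the bundles $E$ of the factors. The identification is equivariant for $A$, and $L$ becomes the
product of the sets $L$. Hence
\begin{equation}\label{fact}
(H_\gamma)_\kappa=\bigoplus_{\sum\gamma_i=\gamma,\ |\gamma_i|=\kappa_i}
(H_{\gamma_1}\otimes\dots\otimes H_{\gamma_k})[\Delta^{-1}].
\end{equation}
Here $\ell_1$ is the sum of the $\ell_1$ of the factors. The field $\partial_i$ adds $e_i(B_1)$ to
$B_1$ and fixes the diagonal blocks of $B_2$, so it is the $x$-translation of the $i$-th factor.
This remains true on $E$, because the differential of $e_i$ along $\mathcal X$ is divisible by
$\prod\psi_j^2$, and $\xi_f$ vanishes for such $f$. The group $\aut(\kappa)$ permutes the factors
with the Koszul signs of the parity $\delta$. There are no other signs, since the numbers $d$ and
the exponents of the $\det V_a$ are even.

\subsection{Standard Modules}
Let $\Phi=H^1_{\{y=0\}}(\C^2,\cO)$. It has the basis $x^iy^{-j-1}$, $i,j\ge0$, to which we give
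the degree $i-j$. Then $\ch\Phi=c$. For a finite dimensional graded representation $U$ of
$SL_2^k\rtimes\aut(\kappa)$ we define the {\em standard module}
\[
S(\kappa,U)=(U\otimes\Phi^{\otimes k})^{\aut(\kappa)}.
\]
The operator $\tr w$ is multiplication by $\sum\kappa_iw(x_i,y_i)$. The operator $\xi$ is the Lie
derivative on tensor fields of type $U$. It is the sum over $i$ of the derivative along $\bar\xi$
in $(x_i,y_i)$ and the action of the Jacobian matrix of $\bar\xi$ through the $i$-th copy of
$\mathfrak{sl}_2$.

\begin{lemma}\label{schur}
Morphisms $S(\kappa,U)\to S(\kappa',U')$ vanish if $\kappa\ne\kappa'$. If $\kappa=\kappa'$, they
are the morphisms of graded representations $U\to U'$.
\end{lemma}

\begin{proof}
Let $\kappa\ne\kappa'$. After exchanging them if necessary, there is a symmetric polynomial $g$
which vanishes on the stratum of $\Sym^n\C$ of type $\kappa$ but not on that of type $\kappa'$.
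Both $g(x)$ and $g(y)$ kill $S(\kappa,U)$. On $S(\kappa',U')$ the first is injective and the second
is surjective. So there are no morphisms in either direction.

Let $\kappa=\kappa'$. We have $S(\kappa,U)_\kappa=U\otimes\Phi^{\otimes k}[\Delta^{-1}]$. On this
space a morphism commutes with $x_i$, with $\kappa_iy_i=\tr(e_i(x)y)$, with
$\partial_{x_i}=\xi_{e_i}$ and with $\partial_{y_i}=\eta_{e_i}$. Hence it is induced by a linear map
$U\to U'$. This map commutes with $\aut(\kappa)$. It also commutes with $\mathfrak{sl}_2^k$, since
the Jacobians of $\bar\xi$ at $k$ distinct points can be prescribed freely.
\end{proof}

Let $\mathcal S$ be the category of modules with a finite filtration whose quotients are standard.
By the lemma and \cite[1.2]{ri}, $\mathcal S$ is closed under kernels, cokernels and extensions.
Its simple objects are the $S(\kappa,U)$ with $U$ irreducible.

\begin{lemma}\label{inS}
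$H_\gamma$ belongs to $\mathcal S$.
\end{lemma}

\begin{proof}
The components of $M^A$ are products $M'$ of Hilbert schemes of points on $\C^2$. Filter $H_\gamma$
by the attracting sets of the $M'$, then by the order of pole along the attracting set, and then by
the order of vanishing along $M'$. The filtration is finite because the weight of $A$ is fixed. Its
quotients are local cohomology groups $H^n_{L\cap M'}(M',\mathcal G)$, where $\mathcal G$ is built
by tensor operations from the $V_a$ and the weight spaces of $T\hat M|_{M'}$. Let
$h:M'\to\Sym^n\C^2$ be the support map. By the Leray spectral sequence, it suffices to show that
$H^i_{\{y=0\}}(\Sym^n\C^2,R^jh_*\mathcal G)$ lies in $\mathcal S$.

For $z\in\Sym^n\C^2$, let $\mathfrak n_z\subset\fL$ consist of the $\xi$ for which $\bar\xi$
vanishes to second order at the points of $z$. Call a graded $\fL$-equivariant coherent sheaf $\cF$
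{\em admissible} if every $\xi\in\mathfrak n_z$ is nilpotent on $\cF/\mathfrak m_z^l\cF$, for all $z$
and $l$. By the Artin--Rees lemma this property passes to equivariant subquotients.

The sheaves $R^jh_*\mathcal G$ are admissible. Indeed, let $\mathfrak a\subset\C\langle x,y\rangle$
be the ideal of the points of $z$. An element $\xi\in\mathfrak n_z$ maps the free algebra into
$\mathfrak a^2+([x,y])$. Since it kills $[x,y]$, it maps this ideal into $\mathfrak a^2$. So $\xi$
is nilpotent modulo every power of $\mathfrak a$. On an infinitesimal neighbourhood of $h^{-1}(z)$
in $\hat M$, some power of $\mathfrak a$ kills $\bigoplus V_a$. Hence $\xi$ integrates to an
algebraic action of the additive group on these neighbourhoods and on $\mathcal G$. Such an action
is unipotent on cohomology, and the theorem on formal functions applies.

We now show that $H^i_{\{y=0\}}(\cF)\in\mathcal S$ for every admissible $\cF$. The fields in $\fL$
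span the tangent spaces of the strata, so the support of $\cF$ is a union of strata. We use
induction on the support. Filtering $\cF$, we may assume that it is a torsion free sheaf on the
closure of one stratum $Z$, of type $\kappa$. It is then locally free on $Z$. The subspaces
$\mathfrak n_z\cF|_z$ form an invariant subbundle, which is proper by Engel's theorem. Filtering
again, we may assume that it is zero.

Pull $\cF$ back to the space of $k$ distinct ordered points in $\C^2$. The action of $\xi$ now
depends only on the $1$-jets of $\bar\xi$ at these points. So it is given by a flat connection and a
parallel action of $\mathfrak{sl}_2^k$. The diagonals have codimension two, so the global sections
form a finitely generated graded module over $\C[x_i,y_i]$. The covariant derivatives lower the
degree and are therefore locally nilpotent. Hence this module is $U\otimes\C[x_i,y_i]$, where $U$
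is the space of flat sections. Thus $\cF$ embeds in the admissible sheaf
$(U\otimes\cO_{\C^{2k}})^{\aut(\kappa)}$, with a cokernel of smaller support. The only local
cohomology of that sheaf is a standard module. This completes the induction.
\end{proof}

\subsection{Multiplicities}
The operator $\ell_1$ raises the degree of $U$ in a composition factor, so it is nilpotent on
$H_\gamma$. Its monodromy filtration is built from kernels and images of its powers, and therefore
lies in $\mathcal S$. Let $\bar H_\gamma$ be the associated graded module. It has a third grading,
the {\em monodromy weight}, which takes the values $-j,-j+2,\dots,j$ on a Jordan string
$v,\ell_1v,\dots,\ell_1^jv$.

Let $U_{\gamma,\kappa}$ be the direct sum of the $U$ over the composition factors $S(\kappa,U)$ of
$\bar H_\gamma$. We define $U_\gamma=U_{\gamma,(n)}$.

\begin{lemma}\label{mult}
As triply graded representations of $\aut(\kappa)$, with Koszul signs on the right,
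\[
U_{\gamma,\kappa}\cong\bigoplus_{\sum\gamma_i=\gamma,\ |\gamma_i|=\kappa_i}
U_{\gamma_1}\otimes\dots\otimes U_{\gamma_k}.
\]
\end{lemma}

\begin{proof}
We use a restriction functor modelled on that of \cite{be}. Let $R_\kappa S\subset S_\kappa$ be the
subspace on which all $\partial_i$ are locally nilpotent.

Let $G$ be a module over $\C[\prod\Sym^{\kappa_i}\C]$ with commuting locally nilpotent translations
$\partial_i$. Then $G=G_0[c_1,\dots,c_k]$, where $c_i$ is the mean of the roots of $\psi_i$ and $G_0$
is the joint kernel of the $\partial_i$. The leading form of $\Delta$ in the $c_i$ has constant
coefficients, so $\Delta$ is injective on $G$. Apply this also to the locally nilpotent part of the
torsion module $G[\Delta^{-1}]/G$. It follows that $G$ is the locally nilpotent part of
$G[\Delta^{-1}]$. Moreover, every $\partial_i$-stable submodule of $G[\Delta^{-1}]$ is the
localization of its intersection with $G$.

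Translation in $x$ lowers the $q$-weight, so this applies to \eqref{fact}. Thus $R_\kappa$ is exact
on subquotients of $H_\gamma$. Monodromy filtrations are compatible with tensor products, so
\begin{equation}\label{res}
R_\kappa\bar H_\gamma=\bigoplus\bar H_{\gamma_1}\otimes\dots\otimes\bar H_{\gamma_k}.
\end{equation}

Let $\mathbb S$ be the free supercommutative algebra on $\bigoplus U_\gamma\otimes\Phi$, with parity
$\delta$. Its part of charge $\gamma$ is $\mathbb S_\gamma=\bigoplus_\kappa S(\kappa,U'_{\gamma,\kappa})$,
where $U'_{\gamma,\kappa}$ is the right hand side of the lemma. It satisfies \eqref{res} too.

We use induction on $|\gamma|$, and then descending induction on $k$. The case $k=1$ is the
definition, so let $k\ge2$. By the first induction and \eqref{res}, $R_\kappa\bar H_\gamma$ and
$R_\kappa\mathbb S_\gamma$ have the same graded character under $\aut(\kappa)$. The character of
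$R_\kappa S(\kappa',U)$ depends only on $U$ as a graded $\aut(\kappa')$-module. So by the second
induction the terms with $\kappa'$ longer than $\kappa$ cancel. For the remaining
$\kappa'\neq\kappa$ we have $R_\kappa S(\kappa',U)=0$, while
$R_\kappa S(\kappa,U)=U\otimes\Phi^{\otimes k}$. Every permutation has a nonzero graded trace on
$\Phi^{\otimes k}$. Dividing by it, we see that $U_{\gamma,\kappa}$ and $U'_{\gamma,\kappa}$ have
the same character.
\end{proof}

The lemma gives $\ch H_\gamma=\ch\mathbb S_\gamma$, which is proposition \ref{left}.

\section{Proof of Proposition \ref{right}}\label{PR}

We will show that the degree and the monodromy weight coincide on $U_\gamma$. First we prove the
Hodge--Riemann relations for the complex moment map of $\Theta$,
\[
\ell=\ell_1+\epsilon\ell_2,\qquad \ell_2=-\tr(B_1B_2)
\]
(subsections \ref{tw}--\ref{hr}). Then we use the action of $SL_2$, which rotates $\ell_2$, to
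remove $\ell_2$ (subsections \ref{cv} and \ref{end}).

We have $M=\C^2\times M^\circ$, where $M^\circ=\{\tr B_1=\tr B_2=0\}$. Accordingly
$H_\gamma=\Phi\otimes H_\gamma^\circ$. In subsections \ref{tw}--\ref{hr} we consider only quadruples
with $\tr B_i=0$. We write $M$ for $M^\circ$ and $2d$ for its dimension.

\subsection{Twistor Family}\label{tw}
Replace the moment map equation by $[B_1,B_2]+IJ=\lambda$, where $\lambda\in\C$ has degree two. Let
$\cM^+\to\C$ be the family of quotients of stable quadruples. Let $\cM^-$ be the family for
quadruples whose transpose is stable, and let $\cU$ be the family of affine quotients. The first two
are smooth over $\C$, and all three agree over $\lambda\neq0$. The bundle $\cE$, the attracting set
$\cL$, and the attracting set $\cL'$ of the opposite flow are defined as before. Put
$\bH^\pm=H^d_{\cL}(\cM^\pm,\cE)$, with the degree shifted by $d$. By the filtration by cells, the
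weight spaces of $\bH^\pm$ for $(t_s,q)$ are free of finite rank over $\C[\lambda]$, and their
formation commutes with restriction to the fibres.

\begin{lemma}\label{wall}
$\bH^+=\bH^-$ inside $\bH^+[\lambda^{-1}]=\bH^-[\lambda^{-1}]$.
\end{lemma}

This is where \eqref{af} is used; the proof is in appendix \ref{pwall}. We write $\bH$ for this module
and $\bH(\lambda)$ for its fibres. Thus $\bH(0)$ is the sum of the $H^\circ_\gamma$ with the given
$\vec n$.

The set $\cL\cap\cL'$ is proper over $\C$. So the symplectic volume form gives a residue pairing
\[
\Res:H^d_{\cL}(\cM^+,\cE)\times H^d_{\cL'}(\cM^+,\cE^\vee)\to\C[\lambda]
\]
of degree zero. It is triangular for the filtrations by cells. On the quotients it is the Grothendieck
residue at a fixed point. Hence it is perfect on weight spaces.

Put $\jmath p=(-B_2^*,B_1^*,-J^*,I^*)$. The map $\sqrt{-1}\,\jmath$ induces an antiholomorphic
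isomorphism $\cM^+\to\cM^-$ over $\lambda\mapsto\bar\lambda$. It reverses the flow of $\Theta$ and
commutes with $SU(2)$. Up to scalars it replaces \eqref{monad} by the adjoint complex, so it
identifies the conjugate of $\cE$ with $\cE^\vee$. Let $\dagger$ denote pullback by this map followed
by complex conjugation. By lemma \ref{wall}, $\Res(\alpha,\beta^\dagger)$ is a perfect sesquilinear
form of degree zero on $\bH$. Different weight spaces are orthogonal. The operators
$\lambda,\ell_1,\ell_2$ are self-adjoint, and $\mathfrak{su}(2)$ acts by skew-adjoint operators.

The space $M$ is a complete hyperk\"ahler manifold, namely the unitary quotient of
\[
[B_1,B_2]+IJ=0,\qquad [B_1,B_1^*]+[B_2,B_2^*]+II^*-J^*J=1 .
\]
Put $p_\lambda=p+\lambda\jmath p$. The maps $(p,\lambda)\mapsto p_\lambda$ and
$(p,\lambda)\mapsto\lambda^{-1}p_\lambda$ identify $\cM^+$ and $\cM^-$ with the charts
$\lambda\ne\infty$ and $\lambda\ne0$ of the twistor space $M\times\PP^1$ \cite{hklr}. We write
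$\mathsf I_\lambda$ for the resulting complex structures on $M$. The $(0,1)$-vectors of
$\mathsf I_\lambda$ are $w+\lambda\mathsf Jw$, where $w\in T^{0,1}M$ and $\mathsf J$ is parallel.
Evaluation on these vectors gives parallel $Sp(d)$-equivariant isomorphisms $\iota_\lambda$ from the
$(0,*)$-forms of $\mathsf I_\lambda$ to those of $\mathsf I_0$.

The bundles $V_a$ and $E_a=\ker d_1\cap\ker d_0^*$ carry their natural unitary connections. For every
$\lambda$ these induce the holomorphic structures of $V_a$ and $E_a$ on the fibre of $\cM^\pm$. For
$E_a$ this holds because the differentials at $p_\lambda$ are $d_0-\lambda d_1^*$ and
$d_1+\lambda d_0^*$, so that $\ker d_1\cap\ker d_0^*$ does not depend on $\lambda$. Let $\nabla$ be
the induced connection on $\cE$.

Put $\rho=(\Theta p,p)$. Then $\ell(p_\lambda)=\ell(p)-\lambda\rho-\lambda^2\overline{\ell(p)}$. We
define
\[
\phi_\lambda=\tfrac12\rho+\lambda\overline{\ell(p)},\qquad
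\phi'_\lambda=\phi_\lambda+\lambda^{-1}\ell(p_\lambda)=-\tfrac12\rho+\lambda^{-1}\ell(p),\qquad
\vartheta=\tfrac12(\bar\partial\rho-\partial\rho).
\]
The form $d\phi_\lambda-\vartheta$ has type $(1,0)$ for $\mathsf I_\lambda$. Indeed, on a pair of
conjugate coordinates with $\rho=|x|^2-|y|^2$ and $\ell=-xy$, it equals
$\bar x\,d(x-\lambda\bar y)-\bar y\,d(y+\lambda\bar x)$.

\begin{lemma}\label{growth}
On the part of $\cL\subset\cM^+$ over a bounded set of $\lambda$, the function $\ell$ is bounded and
$\operatorname{Re}\phi_\lambda\ge C^{-1}|p|^2-C$ for some $C>0$. The same holds for $\phi'_\lambda$
on $\cL\subset\cM^-$ when $\lambda^{-1}$ is bounded.
\end{lemma}

\begin{proof}
Let $K$ be the Killing field of $\sqrt{-1}\,\Theta$. We claim that $|K|\ge C^{-1}|p|$ for large $|p|$.
Otherwise there is a sequence with $|p|\to\infty$ and $|K|/|p|\to0$ for which $p/|p|$ converges. The
limit $p_\infty$ is a nonzero solution of the homogeneous moment map equations. An invariant
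homogeneous polynomial $f$ of $\Theta$-weight $w$ satisfies $|wf|=|Kf|\le C|p|^{\deg f-1}|K|$. So
$f(p_\infty)=0$ if $w\ne0$, and $p_\infty$ gives a fixed point of $\cU_0$ other than the vertex. But
the fixed locus of $\cU_0$ is a cone, and it is finite because $M\to\cU_0$ is proper and surjective.
This proves the claim.

On the fibre over $\lambda$, the flow of $\Theta$ is the gradient flow of
\[
\frac{(\Theta p_\lambda,p_\lambda)}{2(1+|\lambda|^2)}
=\phi_\lambda+\frac{\bar\lambda\,\ell(p_\lambda)}{1+|\lambda|^2}
=\phi'_\lambda-\frac{\lambda\,\ell(\lambda^{-1}p_\lambda)}{1+|\lambda|^2},
\]
and the gradient has length $|K|$. Every point of $\cL$ lies on a trajectory issuing from one of the
finitely many fixed points, and $\ell$ is constant on the trajectory. Integrating along it gives the
lemma.
\end{proof}

\subsection{Harmonic Forms}
Fix a weight space of $\bH$, and denote it again by $\bH$. Let $F_k\subset\bH(1)$ be the image of the
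part of degree $k$. Then $F_{k-2}\subset F_k$ and $F_k/F_{k-2}=\bH(0)_k$.

\begin{lemma}\label{pos}
There are nonzero constants, one for even and one for odd degrees, which depend only on $d$ and have
the following property. Let $\langle\alpha,\beta\rangle$ be $\Res(\alpha,\beta^\dagger)$ multiplied by
the appropriate constant. For every $\tau>0$ there is a decomposition $\bH(1)=\bigoplus G_k$ such that
$F_k=G_k\oplus F_{k-2}$, which is orthogonal for
$g_\tau=\langle e^{\tau\ell}\,\cdot\,,\cdot\,\rangle$. On $G_k$ the form
$(-1)^{\lfloor k/2\rfloor}g_\tau$ is Hermitian and positive definite.
\end{lemma}

\begin{proof}
{\em Step 1: the harmonic space.}
The connection $\nabla+\tau\vartheta$ is unitary. Its $(0,1)$-part for $\mathsf I_\lambda$ is
$e^{-\tau\phi_\lambda}\bar\partial_\lambda e^{\tau\phi_\lambda}$, which is integrable. So its curvature
lies in $\mathfrak{sp}(d)\otimes\operatorname{End}\cE$. By the Lichnerowicz formula, twice its Dolbeault
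Laplacian is the connection Laplacian plus the action of this curvature through $\mathfrak{sp}(d)$.
Therefore $\iota_\lambda$ intertwines the Laplacians, and they commute with multiplication by the
conjugate symplectic form (cf.\ \cite{ve}).

Let $\mathcal H$ be the Hilbert space of square integrable harmonic $(0,d)$-forms for $\mathsf I_0$.
Since $M$ is complete, these forms are closed and coclosed. They are orthogonal to every $L^2$ form
which is the differential of an $L^2$ form. The circle $p\mapsto zp$ acts on $\mathcal H$. We define
the degree on $\mathcal H$ as the circle weight plus $d$.

{\em Step 2: harmonic representatives.}
Choose a semialgebraic neighbourhood $\mathcal N$ of $\cL$ on which the estimates of lemma
\ref{growth} still hold. Take a finite affine cover of $\cM^+$ of which a subfamily covers the
complement of $\cL$. A class $\alpha\in\bH$ is a \v Cech cocycle vanishing on the subfamily. Choose a
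subordinate semialgebraic partition of unity of class $C^3$, whose members outside the subfamily are
supported in $\mathcal N$. It turns $\alpha$ into a $\bar\partial$-closed $(0,d)$-form $\tilde\alpha$
supported in $\mathcal N$. Other choices change $\tilde\alpha$ by $\bar\partial$ of a form of the same
kind.

Continuous semialgebraic functions grow polynomially. So $e^{-\tau\phi_\lambda}\tilde\alpha$ and its
first derivatives have Gaussian decay, locally uniformly in $\lambda$. Let
$\Pi_\lambda\alpha\in\mathcal H$ be the harmonic part of
$\iota_\lambda(e^{-\tau\phi_\lambda}\tilde\alpha|_\lambda)$. It does not depend on the choices.

Now $\tilde\alpha$ is closed on the total space and $\phi_\lambda$ is holomorphic in $\lambda$. So the
$\bar\lambda$-derivative of $\iota_\lambda(e^{-\tau\phi_\lambda}\tilde\alpha|_\lambda)$ is $\iota_\lambda$
of the twisted differential of the contraction of $e^{-\tau\phi_\lambda}\tilde\alpha$ with
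$\partial_{\bar\lambda}$. Hence $\Pi_\lambda\alpha$ is an entire function of $\lambda$. The circle acts
on the twistor space by $(p,\lambda)\mapsto(zp,z^2\lambda)$. If $\alpha$ has degree $k$, it follows
that the component of $\Pi_\lambda\alpha$ of degree $l$ is homogeneous of order $(k-l)/2$ in $\lambda$.
So $\Pi=\Pi_1$ maps $F_k$ to degrees at most $k$.

We repeat this on $\cM^-$, with $\phi'_\lambda$ and $\lambda^{-d}\iota_\lambda$, which are regular at
$\lambda=\infty$. On this chart the circle acts by the inverse scaling. The component of degree $l$ is
now homogeneous of order $(k+l)/2$ in $\lambda^{-1}$. Moreover $\phi_1'=\phi_1+\ell$ on the fibre over
$1$. So $\Pi$ maps $e^{-\tau\ell}F_k$ to degrees at least $-k$.

In the last step we used that $e^{-\tau\ell}\tilde\alpha$ may serve as a representative of
$e^{-\tau\ell}\alpha$. To see this, write $e^{-\tau\ell}$ as a polynomial in $\ell$ plus an entire
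function of $\ell$ times the characteristic polynomial of $\ell$ on $\bH(1)$, and recall that $\ell$ is
bounded on $\mathcal N$.

{\em Step 3: primitivity.}
We use the argument of \cite{hi}. The symplectic form of $\mathsf I_0$ is homogeneous, so its conjugate
is $d\eta$ for a semialgebraic form $\eta$. The $(0,2)$-part of $d\eta$ for $\mathsf I_1$ is a nonzero
multiple of the conjugate symplectic form of $\mathsf I_1$. Its product with
$e^{-\tau\phi_1}\tilde\alpha$ is the twisted differential of
$\eta^{0,1}\wedge e^{-\tau\phi_1}\tilde\alpha$, and so has no harmonic part. Thus $\Pi\alpha$ takes values
in the primitive part of $\Lambda^{0,d}$, which is an irreducible representation of $Sp(d)$.

{\em Step 4: the pairing.}
On the fibre over $1$, the map $\sqrt{-1}\,\jmath$ is the isometry $p\mapsto-\sqrt{-1}\,p$ of $M$. Hence
$\phi_1+\phi_1^\dagger=-\ell$ there. By lemma \ref{growth}, the supports of $\tilde\alpha$ and
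$\tilde\beta^\dagger$ meet in a compact set. Up to a constant, $\Res(e^{\tau\ell}\alpha,\beta^\dagger)$
is therefore the integral of
\[
(e^{-\tau\phi_1}\tilde\alpha)\wedge(e^{-\tau\phi_1}\tilde\beta)^\dagger
\]
against the symplectic volume form. Both factors are closed $L^2$ forms, for dual connections. So we may
replace them by their harmonic parts.

On a harmonic form of degree $l$, the operation $\dagger$ is a fixed parallel antilinear map times
$(\sqrt{-1})^{\,l}$. By step 3 and Schur's lemma, the integrand is a fixed nonzero multiple of the
pointwise Hermitian product. Thus
\[
\Res(e^{\tau\ell}\alpha,\beta^\dagger)=C_d\sum_l(\sqrt{-1})^{\,l}\,\big((\Pi\alpha)_l,(\Pi\beta)_l\big)_{L^2}.
\]
The left hand side is nondegenerate, so $\Pi$ is injective.

Put $G_k=F_k\cap e^{-\tau\ell}F_{-k}$. By step 2, $\Pi G_k$ has degree exactly $k$, so the sum of the
$G_k$ is direct. Perfectness gives $\dim\bH(0)_l=\dim\bH(0)_{-l}$ for all $l$, and therefore
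$\dim G_k\ge\dim\bH(0)_k$. Equality must hold for all $k$. The lemma follows, with the constants
$C_d^{-1}$ and $(\sqrt{-1}\,C_d)^{-1}$.
\end{proof}

\subsection{Hodge--Riemann Relations}\label{hr}
Let $H=\bigoplus H_k$ be a graded space with a nondegenerate Hermitian form of degree zero. Let $\ell$ be
a self-adjoint operator of degree two. A vector $v\in H_{-k}$, $k\ge0$, is {\em primitive} if
$\ell^{k+1}v=0$. We say that $\ell$ {\em polarizes} $H$ if all maps $\ell^k:H_{-k}\to H_k$ are bijective,
and $\varepsilon_k\langle\ell^kv,v\rangle>0$ for every nonzero primitive $v\in H_{-k}$. Here
$\varepsilon_k$ are signs with $\varepsilon_{k+2}=-\varepsilon_k$.

\begin{lemma}\label{limit}
Let $\bH$ be a graded free $\C[\lambda]$-module of finite rank, with a perfect sesquilinear form of
degree zero for which $\lambda$ is self-adjoint. Let $\ell$ be a self-adjoint $\C[\lambda]$-linear
operator of degree two. If the conclusion of lemma \ref{pos} holds for all $\tau>0$, then $\ell$
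polarizes $\bH(0)$, with $\varepsilon_k=(-1)^{\lfloor-k/2\rfloor}$.
\end{lemma}

The proof is in appendix \ref{plimit}. It follows that $\ell_1+\epsilon\ell_2$ polarizes
$H^\circ_\gamma$ for all small $\epsilon>0$. The form does not depend on $\epsilon$, and the signs are the
same for all $q$-weights.

We now use a theorem which goes back to \cite{cks}; for the form used here see
\cite[Theorems 1.7, 1.9 and Corollary 1.11]{ahl}. Suppose that $\ell_1,\ell_2$ commute, and that
$\ell_1+\epsilon\ell_2$ polarizes a finite dimensional space for all small $\epsilon>0$. Give
\[
\cP_j=\ker\ell_1^{j+1}\big/\big(\ker\ell_1^j+\ell_1\ker\ell_1^{j+2}\big)
\]
the form $\langle\ell_1^j\,\cdot\,,\cdot\,\rangle$, and shift its degree by $+j$. Then $\ell_2$ polarizes
$\cP_j$, with the signs $\varepsilon_{k+j}$.

We apply this to each $q$-weight space of $H_\gamma^\circ$. Since $\mathfrak{sl}_2$ commutes with
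$\ell_1$, the space $\cP_j(H^\circ_\gamma)$ is polarized by $\ell_2$ and carries a skew-adjoint action
of $\mathfrak{su}(2)$.

\subsection{Convexity}\label{cv}

\begin{lemma}\label{convex}
Let $k>0$, and let $U\subset\cP_j(H_\gamma^\circ)$ be a finite dimensional $\mathfrak{sl}_2$-stable subspace
of degree $k$ which is killed by $\ell_2$. Then $U=0$.
\end{lemma}

\begin{proof}
In this proof we write $\ell=\ell_2$. Let $\xi\in\mathfrak{su}(2)$ generate the real rotations of
$(B_1,B_2)$. We normalize it so that $\ell'=[\xi,\ell]$ satisfies $[\xi,\ell']=-\ell$. The operator $\ell'$
is multiplication by a quadratic function. It is self-adjoint, commutes with $\ell$, and kills $U$. For
$v\in U$ consider the formal power series
\[
g_v(\tau)=\varepsilon\,\langle(\ell+\tau\ell')^{-k}v,v\rangle ,
\]
where $\varepsilon$ is the sign of the polarization in degree $-k$.

Put $w=\ell^{-k}v$. It is primitive, so $g_v(0)>0$ if $v\ne0$. Since $\ell^k\ell'w=0$, we can write
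$\ell'w=w_0+\ell w_1$ with $w_0,w_1$ primitive; here $w_0=0$ if $k=1$. The derivative of
$(\ell+\tau\ell')^{-k}v$ at $\tau=0$ is $-kw_1$. Writing $|\cdot|$ for the norm which the polarization
gives to primitive vectors, we get
\begin{align*}
g_v''(0)&=2k^2|w_1|^2-k(k-1)\,\varepsilon\langle\ell^{k-2}\ell'w,\ell'w\rangle\\
&=k(k+1)|w_1|^2+k(k-1)|w_0|^2\ \ge\ 0 .
\end{align*}

Let $g$ be the sum of the $g_v$ over an orthonormal basis of $U$, for an $SU(2)$-invariant inner product.
We have $e^{\tau\xi}\ell e^{-\tau\xi}=\ell\cos\tau+\ell'\sin\tau$ as formal series, and $e^{\tau\xi}$
preserves both the form and this inner product. Hence $g(\tau)=(1+\tau^2)^{-k/2}g(0)$. So
$0\le g''(0)=-kg(0)$, and $U=0$.
\end{proof}

\subsection{Proof of Proposition \ref{right}}\label{end}
We prove by induction on $n=|\gamma|$ that the degree equals the monodromy weight on $U_\gamma$. We have
\begin{equation}\label{strings}
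\bar H_\gamma=\bigoplus_j\cP_j(H_\gamma)\otimes\C[\ell_1]/(\ell_1^{j+1})
\end{equation}
in $\mathcal S$. The shifted degree on $\cP_j$ is the degree minus the monodromy weight. So we must show
that the factors $S((n),U)$ of $\cP_j(H_\gamma)$ have $U$ in degree zero. By lemma \ref{mult} and the
induction hypothesis, this holds for the factors $S(\kappa,U)$ with $k\ge2$ parts.

Put $\cP=\cP_j(H_\gamma^\circ)$. It is the joint kernel of $\tr y$ and the $x$-translation on
$\cP_j(H_\gamma)$. Taking this kernel is exact, since it just removes the factor $\Phi$ of the centre of
mass. So $\cP$ has a finite filtration with quotients $(U\otimes\Phi^{\otimes(k-1)})^{\aut(\kappa)}$. It is
a filtration by modules over the ring of translation invariant symmetric polynomials in $x$. Let
$\mathfrak m$ be the maximal graded ideal of this ring.

A quotient with $k\ge2$ has only one local cohomology group, $H^{k-1}_{\mathfrak m}$. It lies in negative
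degrees, because $U$ has degree zero. A quotient with $k=1$ is the finite dimensional space $U$. Hence
$H^1_{\mathfrak m}$ of every step of the filtration lies in negative degrees. It follows that
$H^0_{\mathfrak m}(\cP)$ is finite dimensional. In each nonnegative degree it has the same dimension as the
sum of the quotients with $k=1$.

Vector fields and functions preserve torsion, so $H^0_{\mathfrak m}(\cP)$ is stable under $\mathfrak{sl}_2$
and $\ell_2$. Its part of top degree is killed by $\ell_2$. By lemma \ref{convex} that degree is not
positive. So no quotient with $k=1$ has positive degree.

The character of $\cP$ is invariant under $u\mapsto u^{-1}$, because $\ell_2$ polarizes $\cP$. The
characters of the quotients with $k\ge2$ are invariant too, because $c$ is. So no quotient with $k=1$ has
negative degree either. This completes the induction.

By \eqref{strings}, $U_\gamma$ is now a direct sum over $j$ of $SL_2$-modules of degree zero, each tensored
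with a string of degrees $-j,-j+2,\dots,j$. This proves proposition \ref{right}. \qed

\appendix

\section{Proof of Lemma \ref{wall}}\label{pwall}

Let $\pi_\pm:\cM^\pm\to\cU$ be the projections. It suffices to show that the identity over $\lambda\ne0$
extends to an isomorphism $R\pi_{+*}\cE\cong R\pi_{-*}\cE$. The lemma then follows by taking cohomology with
supports in the attracting set of $\cU$. The factor $\C^2$ plays no role, so we restore it.

A point of $\cU_0$ consists of a framed bundle and a zero-cycle $\sum_il_{a,i}z_{a,i}$ for each $a$. The
fibre of $\pi_\pm$ over it is a product of punctual Quot schemes. These are irreducible, and the product has
dimension $e=\sum(r_al_{a,i}-1)$ \cite{el}. The stratum through the point has codimension $2e$ in $\cU_0$.

Let $\cU^{\le e}\subset\cU$ be the open set where the fibres have dimension at most $e$. Both projections
are isomorphisms over $\cU^{\le0}$. For $e>0$ let $j:\cU^{\le e-1}\to\cU^{\le e}$ be the inclusion, and let
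$Y$ be the preimage of the complement under $\pi=\pi_\pm$. It has codimension $e+1$, so
$\mathcal H^i_Y(\cE)=0$ for $i\le e$. We will prove
\begin{equation}\label{van}
\pi_*\mathcal H^{e+1}_Y(\cE)=0 .
\end{equation}
On $\cU^{\le e}$ the complex $R\pi_*\cE$ lies in degrees at most $e$. So \eqref{van} gives
$R\pi_*\cE=\tau_{\le e}Rj_*j^*R\pi_*\cE$, and the isomorphism extends by induction on $e$. Transposition
exchanges the two families and replaces $\cE$ by $\cE^\vee\cong\cE$. So it is enough to treat $\pi_+$.

Let $Y^\circ\subset Y$ be the smooth dense open set of tuples of sheaves $(\cF_a)$ for which the quotients
$\cF_a^{\vee\vee}/\cF_a$ are structure sheaves of disjoint curvilinear schemes. A section of
$\mathcal H^{e+1}_Y(\cE)$ is determined by its restriction to a dense open subset of $Y$. On $Y^\circ$ this
sheaf is filtered by the order of pole, with quotients
\begin{equation}\label{quot}
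\cE\otimes\det N\otimes\Sym^iN,\qquad i\ge0,
\end{equation}
where $N$ is the normal bundle of $Y^\circ$ in $\cM^+$. It suffices to find, through each point of
$Y^\circ$, a rational curve $C\subset Y^\circ$ contracted by $\pi$ on which these bundles have no sections.

Let $F$ be the fibre of $\pi|_{Y^\circ}$ through the point. The symplectic form restricted to $Y^\circ$ is
generically a pullback from the stratum \cite[Lemma 2.9]{ka}. So $TF$ is orthogonal to $TY^\circ$, and by
dimension it is the whole orthogonal. Thus $N|_F$ is an extension of $\cO$ by $T^*F$. The fibre $F$ is
homogeneous under changes of formal coordinates and trivializations, so $TF$ is globally generated.

Choose $a$ and a connected component $Z$ of the curvilinear scheme of $\cF_a$, of length $l$. Trivialize
$\cF_a^{\vee\vee}$ along $Z$ so that the quotient map $\cO_Z^{r_a}\to\cO_Z$ is the first projection. Let $C$
be the pencil spanned by the first two projections. The surjections onto $\cO_Z$ form a jet scheme of
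$\PP^{r_a-1}$, and $C$ is a line of constant jets. So $TF$ has degree $lr_a$ on $C$. Therefore $N|_C$ is
filtered by line bundles of nonpositive degree, and it has degree $-lr_a$.

The fibre of $E_b$ is $\Ext^1(\cF_b,\cF_{b+1}(-1))$. Along $C$ the sheaf $\cF_a$ is the kernel of a
surjection from a fixed sheaf onto $\cO_Z\boxtimes\cO_C(1)$. The other sheaves are fixed and locally free
near $Z$. So $E|_C$ is filtered by trivial bundles, $lr_{a-1}$ copies of $\cO(1)$, and $lr_{a+1}$ copies of
$\cO(-1)$. Hence $\cE|_C$ is filtered by line bundles of degree at most $l(r_{a-1}+r_{a+1})/2$. By
\eqref{af}, the bundles \eqref{quot} are filtered on $C$ by line bundles of negative degree. This proves
\eqref{van}. \qed

\section{Proof of Lemma \ref{limit}}\label{plimit}

The argument is a sharp form of the Schwarz lemma for period maps. Even and odd degrees are orthogonal, so
we may assume that only one parity occurs. Put $H=\bH(0)$, and let $\mathsf h$ be its degree operator. Let
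$e_\tau:H\to\bH(1)$ be the splitting given by the $G_k$. It carries the forms
$(-1)^{\lfloor k/2\rfloor}g_\tau|_{G_k}$ to an inner product $h_\tau$ on $H$. Adjoints and Hilbert--Schmidt
norms refer to $h_\tau$, and a dot denotes $d/d\tau$.

The operator $\ell$ is self-adjoint for $g_\tau$ and maps $F_k$ to $F_{k+2}$. Hence
\[
e_\tau^{-1}\ell e_\tau=\ell_++\ell_0-\ell_+^*,
\]
where $\ell_+$ is the operator induced by $\ell$ on $H$ and $\ell_0=\ell_0^*$ preserves the degree.
Differentiating $g_\tau(e_\tau v,e_\tau w)$ gives $e_\tau^{-1}\dot e_\tau=\ell_+^*$ and
$\dot h_\tau=h_\tau(\ell_0\,\cdot\,,\cdot\,)$. Differentiating the displayed equation then gives
\begin{equation}\label{toda}
\dot\ell_0=[\ell_+,\ell_+^*],\qquad \frac{d}{d\tau}\ell_+^*=[\ell_+^*,\ell_0].
\end{equation}
For $f=\|\ell_+\|^2$ we obtain
\[
\dot f=\tr([\ell_0,\ell_+]\ell_+^*),\qquad
\ddot f=\|[\ell_+,\ell_+^*]\|^2+\|[\ell_0,\ell_+]\|^2,\qquad
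2f=\tr(\mathsf h[\ell_+,\ell_+^*]).
\]
Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{schwarz}
(f\ddot f-\dot f^2)\tr\mathsf h^2\ge4f^3 .
\end{equation}

Let $\Delta_k(\tau)$ be the determinant of $g_\tau$ on $F_k$. It is an entire function; let $o_k$ be its
order of vanishing at $0$. By \eqref{toda}, the second derivative of $\log|\Delta_k|$ is
$-\|\ell_+|_{H_k}\|^2$. So $f$ is meromorphic at $0$, with leading term $\tau^{-2}\sum o_k$. Comparing leading
terms in \eqref{schwarz}, we get
\begin{equation}\label{upper}
\sum_ko_k\le\tfrac12\tr\mathsf h^2 .
\end{equation}

On the other hand, take a homogeneous basis $v_i$ of $\bH$, of degrees $k_i$. The pairing
$\langle\ell^lv_i,v_j\rangle$ is a multiple of $\lambda^{l+(k_i+k_j)/2}$. So, as $\tau\to0$, the number
$\tau^{(k_i+k_j)/2}g_\tau(v_i,v_j)$ tends to the pairing $\langle e^{\ell_+}v_i,v_j\rangle$ on $H$. It follows
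that
\[
o_k\ge m_k:=-\sum_{k_i\le k}k_i ,
\]
with equality if and only if the limit form is nondegenerate on $H_{\le k}$. The degrees $k_i$ are symmetric
about zero, so $\sum_km_k=\frac12\tr\mathsf h^2$. By \eqref{upper} we have equality for every $k$. The limit
form therefore has the same signature on $H_{\le k}$ as $g_\tau$ has on $F_k$.

By rescaling, the forms $\langle e^{\tau\ell_+}\cdot\,,\cdot\,\rangle$ on $H$ satisfy the hypothesis of the
lemma for all $\tau>0$. So \eqref{toda} applies to them. For these forms $h_\tau=\tau^{-k}h_1$ on $H_k$, so
$\ell_0=-\mathsf h/\tau$. At $\tau=1$, equation \eqref{toda} says that $[\ell_+,\ell_+^*]=\mathsf h$. We have
an $\mathfrak{sl}_2$-triple, and so $\ell_+^k:H_{-k}\to H_k$ is bijective.

Finally, a primitive $v\in H_{-k}$ is orthogonal to $H_{<-k}$ for $\langle e^{\ell_+}\cdot\,,\cdot\,\rangle$.
Hence $\langle e^{\ell_+}v,v\rangle=\langle\ell_+^kv,v\rangle/k!$ has the sign $(-1)^{\lfloor-k/2\rfloor}$
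when $v\ne0$. \qed

\end{document}
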